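\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{maincor}[main]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\ot}{ot}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\Col}{Col}
\newcommand{\rest}{{\restriction}}

\title{Minimal generic hugeness is inconsistent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove in ZFC that no successor cardinal $\kappa$ is generically huge by a $\kappa^+$-c.c.\ forcing. Hence there is no normal, fine, $\kappa$-complete, $\kappa^+$-saturated ideal on $[\kappa^+]^\kappa$, and each of Foreman's minimal generic $n$-hugeness axioms is inconsistent. We also prove that a $3$-huge embedding with critical sequence $\langle\kappa_i\rangle$ cannot be generically lifted to a forcing extension with only finitely many cardinals between $\kappa_2$ and $\kappa_3$. So the lifting method that gives Chang's Conjecture for pairs and triples cannot be extended to quadruples.
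\end{abstract}

\maketitle

\section{Introduction}

A \emph{generic embedding} is an elementary embedding $j:V\to M$, with $M$ transitive, that is definable in a forcing extension $V[G]$. Closure of $M$ under sequences refers to sequences from $V[G]$. A cardinal $\kappa$ is \emph{$\mathbb P$-generically $n$-huge} if $\mathbb P$ forces that there is such a $j$ with critical point $\kappa$ and with $M$ closed under $j^n(\kappa)$-sequences. We call $j(\kappa)$ the \emph{target}, and ``huge'' means $1$-huge.

Foreman \cite{F2,F3} proposed generic large cardinals as new axioms for mathematics. His model examples are the following. For regular $\mu$, the cardinal $\kappa=\mu^+$ is \emph{minimally generically $n$-huge} if there is a normal, fine, $\kappa$-complete ideal on $[\kappa^{+n}]^{\kappa^{+n-1}}$ whose quotient has a dense set isomorphic to $\Col(\mu,\kappa)$. In \cite{E3} the same term means that $\kappa$ is $\Col(\mu,\kappa)$-generically $n$-huge. These axioms settle classical problems. For example, if $\omega_1$ is minimally generically huge, then CH holds and there is a Suslin line \cite{F3}.

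\subsection*{Previous results}
The known inconsistencies in this family involve two hypotheses at once.
\begin{itemize}
\item Woodin showed that, under CH, an $\omega_1$-dense ideal on $\omega_1$ is incompatible with a normal ideal on $[\omega_2]^{\omega_1}$ with quotient $\Col(\omega,{<}\omega_2)$. Eskew \cite{E1} generalized this and removed CH.
\item Woodin showed that $\omega_1$ cannot be minimally generically $3$-huge while $\omega_3$ is minimally generically huge. Eskew improved this in \cite{E2}, and then showed in \cite{E3} that $\kappa$ and $\kappa^+$ cannot both be minimally generically huge. He also showed there that certain standard collapses do not produce a model of even one of these axioms.
\end{itemize}

On the positive side, Magidor \cite{M} obtained from a huge cardinal an $\omega_3$-saturated normal ideal on $[\omega_3]^{\omega_1}$. A $\kappa^{++}$-saturated normal ideal on $[\kappa^{++}]^\kappa$ is constructed in \cite[\S3]{E1} for $\kappa$ the successor of a regular cardinal. Eskew and Hayut \cite{EH} showed that all successors of regular cardinals can be minimally generically \emph{almost} huge simultaneously.

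This left the basic questions open. Can a successor cardinal $\kappa$ carry a normal, $\kappa$-complete, $\kappa^+$-saturated ideal on $[\kappa^+]^\kappa$ \cite[\S3]{E1}? Can any successor cardinal be minimally generically huge, and can $\omega_1$ be generically huge by an $\omega_2$-c.c.\ forcing \cite[\S3]{E3}?

\subsection*{New results}
We answer these questions negatively, with no assumption on cardinal arithmetic.

\begin{main}\label{A}
Let $V[G]$ be a $\lambda$-c.c.\ forcing extension, and let $j:V\to M\subseteq V[G]$ be a generic embedding with critical point $\kappa$ and $j(\kappa)=\lambda$. Suppose that $\lambda=\rho^+$ in $V$.
\begin{enumerate}[(a)]
\item $M$ is not closed under $j(\lambda)$-sequences.
\item If $\rho$ is regular in $V$, then $M$ is not closed under $j(\rho)$-sequences.
\end{enumerate}
\end{main}

\begin{maincor}\label{B}
Let $\kappa$ be a successor cardinal.
\begin{enumerate}[(1)]
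\item $\kappa$ is not $\mathbb P$-generically huge for any $\kappa^+$-c.c.\ $\mathbb P$.
\item There is no normal, fine, $\kappa$-complete, $\kappa^+$-saturated ideal on $[\kappa^+]^\kappa$. In particular, Woodin's ideal on $[\omega_2]^{\omega_1}$ does not exist.
\item $\kappa$ is not minimally generically $n$-huge for any $n\geq1$, in either sense.
\end{enumerate}
\end{maincor}

By Theorem~\ref{A}(a), if a cardinal is generically $2$-huge with target $\lambda$ by a $\lambda$-c.c.\ forcing, then $\lambda$ is weakly inaccessible. Inaccessible targets do occur: collapse an $n$-huge $\kappa$ with $\Col(\omega,{<}\kappa)$. The closure bound in (b) is also sharp. In Magidor's model $\rho=\kappa^+$ and $j(\rho)=\lambda^+$, and $M$ is closed under all sequences of length less than $j(\rho)$.

For the target $\kappa^+$, the chain condition can be weakened.

\begin{main}\label{C}
Suppose that $j:V\to M\subseteq V[G]$ is a generic embedding with critical point $\kappa$, that $j(\kappa)=(\kappa^+)^V$, and that $M$ is closed under $j(\kappa)$-sequences. Then $V[G]$ either collapses $(\kappa^{++})^V$ or destroys a stationary subset of $(\kappa^+)^V$.
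\end{main}

The method also applies to a second problem. Kunen \cite{K} obtained $(\omega_2,\omega_1)\twoheadrightarrow(\omega_1,\omega)$ by collapsing the critical sequence of a huge embedding and then lifting the embedding generically. Foreman \cite{F1} obtained $(\omega_3,\omega_2,\omega_1)\twoheadrightarrow(\omega_2,\omega_1,\omega)$ in the same way from a $2$-huge embedding. The consistency of
\[(\omega_4,\omega_3,\omega_2,\omega_1)\twoheadrightarrow(\omega_3,\omega_2,\omega_1,\omega)\]
is open. Attempts to extend Foreman's construction meet a problem of ``ghost coordinates''; see \cite[p.~1040]{F3} and \cite{ES}. We show that no choice of forcing allows the corresponding lifting.

\begin{main}\label{D}
Let $j:V\to M$ be an elementary embedding definable in $V$, with critical point $\kappa_0$ and $\kappa_{i+1}=j(\kappa_i)$. Suppose that $j\rest\beta\in M$ for all $\beta<\kappa_3$. Let $W$ be a forcing extension of $V$. Suppose that, in a forcing extension of $W$, $j$ extends to an elementary embedding of $W$ into a transitive class. Then $W$ has infinitely many cardinals between $\kappa_2$ and $\kappa_3$.
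\end{main}

In particular, one cannot make $\aleph_\omega$ J\'onsson by lifting an I2 embedding to a model in which $\sup_n\kappa_n=\aleph_\omega$. Theorem~\ref{D} concerns lifted embeddings only. It does not refute Chang's Conjecture for quadruples, and it does not decide whether $\aleph_\omega$ can be J\'onsson.

\subsection*{The idea}
We study colorings of ordinals that behave like the cofinality function of an inner model. Under the hypotheses to be refuted, there is a finest such coloring $t$ on $\kappa$, modulo clubs. Then $j(t)$ is a finest one in $M$. But the cofinality function of $V$ is such a coloring in $M$, and it separates two stationary sets on which $j(t)$ has the same value.

Combining many reflected copies of the ground model was suggested by Usuba's work on intersections of grounds \cite{U}. Recovering information about $V$ inside $M$ from a small parameter is in the spirit of \cite{E3}. Lemma~\ref{chang} is a variant of the known argument that Chang's Conjecture refutes $\square_{\omega_1}$; see \cite{T}. The proofs use only standard facts about forcing and generic ultrapowers.

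\section{Coherent colorings}\label{colorings}

Limit ordinals are nonzero, and all clubs are taken to consist of limit ordinals. A \emph{ladder} on a limit ordinal $\beta$ is a continuous, strictly increasing, cofinal map $c:\cf\beta\to\beta$. We have $\cf(c(i))=\cf i$ for limit $i$. If $\cf\beta>\omega$, any two ladders on $\beta$ agree on a club.

Fix a regular uncountable $\kappa$ and a cardinal $\rho\geq\kappa$. Put $\lambda=\rho^+$ and
\[S=\{\eta<\lambda:\eta\text{ is a limit ordinal and }\cf\eta<\kappa\}.\]
A \emph{coloring} is any function with domain $S$.

If $\rho$ is regular, a \emph{filtration} of $\beta<\lambda$ is a continuous $\subseteq$-increasing sequence $\langle x_\xi:\xi<\rho\rangle$ of sets of size less than $\rho$ with union $\beta$. Any two filtrations of $\beta$ agree on a club. If $\beta\in S$, then $x_\xi$ is cofinal in $\beta$ for all large $\xi$. For such $\xi$, the ordinal $\ot x_\xi$ lies in $S\cap\rho$ and has the same cofinality as $\beta$.

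\begin{definition}
Let $t$ be a coloring.
\begin{enumerate}[(1)]
\item $t$ is \emph{coherent} if, for every $\beta<\lambda$ with $\cf\beta\geq\kappa$ and every ladder $c$ on $\beta$, there is a club $C\subseteq\cf\beta$ such that $t(c(i))=t(i)$ for all $i\in C\cap S$.
\item For regular $\rho$, $t$ is \emph{canonical} if, for every $\beta\in S$ and every filtration $\langle x_\xi\rangle$ of $\beta$, we have $t(\ot x_\xi)=t(\beta)$ for club many $\xi<\rho$.
\item $t$ \emph{determines} a coloring $u$ if there is a club $C\subseteq\kappa$ such that, for all $i,i'\in C$, $t(i)=t(i')$ implies $u(i)=u(i')$.
\end{enumerate}
\end{definition}

In (1) and (2) it suffices to check one ladder or one filtration for each $\beta$. A canonical coloring is definable from its restriction to $\rho$.

Both coherence and canonicity pass from $t$ to any composition $h\circ t$. Both also pass to the \emph{product} $\eta\mapsto\langle t_\alpha(\eta):\alpha<\delta\rangle$ of $\delta<\kappa$ colorings, because the relevant club filters are $\kappa$-complete.

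\section{Proof of Theorem \ref{A}}\label{proofA}

Suppose that the theorem fails. There are two cases, which we treat together.
\begin{itemize}
\item \emph{Case (a).} $M$ is closed under $j(\lambda)$-sequences. Here \emph{good} means coherent.
\item \emph{Case (b).} $\rho$ is regular and $M$ is closed under $j(\rho)$-sequences. Here \emph{good} means coherent and canonical.
\end{itemize}

Put $\sigma=j(\rho)\geq\lambda$ and $\nu=j(\lambda)$. In both cases $M$ is closed under $\sigma$-sequences. Together with the $\lambda$-c.c., this gives the following facts.
\begin{enumerate}
\item[(F1)] $M$ and $V[G]$ have the same bounded subsets of $\nu$, and $\nu=\sigma^+$ in each of $V$, $M$ and $V[G]$. The cardinal $\lambda$ is regular in all three models, and in case (b) so is $\sigma$.
\item[(F2)] For limit $\beta<\nu$, if either $\cf^V\beta$ or $\cf^M\beta$ is at least $\lambda$, then the two are equal.
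\item[(F3)] If $\theta\geq\lambda$ is regular, then every club of $\theta$ in $V[G]$ contains a club from $V$.
\end{enumerate}
In particular,
\[S^*:=j(S)=\{\eta<\nu:\eta\text{ is a limit ordinal and }\cf^V\eta<\lambda\}.\]

For functions on $S^*$, the notions of Section~\ref{colorings} are understood with $(\lambda,\sigma,\nu)$ in place of $(\kappa,\rho,\lambda)$. By (F1), they are absolute between $M$ and $V[G]$. Fix in $V$ a ladder $c_\beta$ on each limit $\beta<\nu$.

\begin{lemma}\label{inM}
Every ordinal-valued coloring of $S^*$ that is good in $V[G]$ belongs to $M$.
\end{lemma}

\begin{proof}
In case (a) this follows from the closure of $M$. In case (b) the restriction of the coloring to $\sigma$ belongs to $M$. The coloring is canonical, and $M$ has the same filtrations and clubs of $\sigma$ as $V[G]$. So $M$ can define the coloring from that restriction.
\end{proof}

\subsection{The action of $j$ on colorings}
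For $\xi<\lambda$ let
\[e(\xi)=\sup\{j(\eta)+1:\eta<\xi\}.\]
Thus $e(\xi)=\sup j[\xi]$ for limit $\xi$, and $e(\kappa)=\kappa$. The map $e$ belongs to $M$, where it is a ladder on $\sup j[\lambda]$. This ordinal is below $\nu$, since $\nu>\lambda$ is regular in $M$.

Let $u\in V$ be any coloring. Since $j$ is continuous at ordinals of cofinality less than $\kappa$,
\begin{equation}\label{small}
j(u)(e(\xi))=j(u(\xi))\qquad\text{for }\xi\in S.
\end{equation}

Now let $\xi<\lambda$ have $V$-cofinality $\theta\geq\kappa$. Then $\cf^M e(\theta)\leq\theta<\lambda\leq j(\theta)$, and $j(\theta)$ is regular in $M$. So $e(\theta)<j(\theta)$, and $e(\theta)\in j(C\cap S)$ for every club $C\subseteq\theta$ in $V$. By continuity, $j(c_\xi)(e(\theta))=e(\xi)$. Therefore $j(u)(e(\xi))=j(u\circ c_\xi)(e(\theta))$.

It follows that, if $\xi,\xi'<\lambda$ have the same $V$-cofinality $\theta\geq\kappa$ and $C\in V$ is club in $\theta$, then
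\begin{equation}\label{large}
u\circ c_\xi=u\circ c_{\xi'}\text{ on }C\cap S
\quad\Longrightarrow\quad
j(u)(e(\xi))=j(u)(e(\xi')).
\end{equation}

\begin{lemma}\label{formula}
If $t\in V$ is coherent, then for club many $\xi<\lambda$,
\[
j(t)(\xi)=
\begin{cases}
j(t(\xi))&\text{if }\xi\in S,\\
j(t)(e(\theta))&\text{if }\theta=\cf^V\xi\geq\kappa.
\end{cases}
\]
\end{lemma}

\begin{proof}
Since $j(t)$ is coherent in $M$, we have $j(t)(\xi)=j(t)(e(\xi))$ for club many $\xi<\lambda$. In the first case apply \eqref{small}. In the second apply \eqref{large} with $\xi'=\theta$; its hypothesis holds because $t$ is coherent.
\end{proof}

\begin{lemma}\label{chang}
In $V$, every coherent coloring takes fewer than $\kappa$ values on some club of $\kappa$. Hence, in $M$, every coherent coloring of $S^*$ takes fewer than $\lambda$ values on some club of $\lambda$.
\end{lemma}

\begin{proof}
Let $t\in V$ be coherent, and let $D\in M$ be a club as in Lemma~\ref{formula}. If $\xi\in D\cap S$, then
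\[j(t(\xi))=j(t)(\xi)\in\ran(j(t)\rest\lambda)=j(\ran(t\rest\kappa)),\]
so $t(\xi)\in\ran(t\rest\kappa)$. Thus every value of $j(t)$ on $D$ lies in
\[j[\ran(t\rest\kappa)]\ \cup\ \{j(t)(e(\theta)):\kappa\leq\theta\leq\rho,\ \theta\text{ regular in }V\}.\]
This set has size at most $|\rho|<\lambda$ in $V[G]$. So $M$ satisfies that $j(t)$ takes fewer than $j(\kappa)$ values on a club of $j(\kappa)$. Elementarity gives the first assertion. Applying $j$ to the first assertion gives the second.
\end{proof}

\subsection{Products of $\kappa$ many colorings}
A product of $\kappa$ good colorings need not be coherent. The following lemma is the main step of the proof.

\begin{lemma}\label{key}
In $V$, let $t_\alpha:S\to2$ be good for each $\alpha<\kappa$, and put $s(\eta)=\langle t_\alpha(\eta):\alpha<\kappa\rangle$. Then there are an ordinal $\beta<\lambda$ of cofinality $\kappa$ and a ladder $c$ on $\beta$ such that $s\circ c$ takes fewer than $\kappa$ values on some club of $\kappa$.
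\end{lemma}

\begin{proof}
For $\eta\in S^*$ put
\[s^*(\eta)=\langle j(t_\alpha)(\eta):\alpha<\kappa\rangle.\]
In $M$ this is a product of fewer than $\lambda$ good colorings, so it is good.

In $V[G]$, define an equivalence relation on $S^*$. Put $\eta\approx\eta'$ if $\eta$ and $\eta'$ have the same $V$-cofinality $\theta$ and one of the following holds:
\begin{itemize}
\item $\theta<\kappa$ and $s^*(\eta)=s^*(\eta')$;
\item $\theta\geq\kappa$, and $s^*\circ c_\eta$ and $s^*\circ c_{\eta'}$ agree on a club of $\theta$ \emph{that belongs to $V$}.
\end{itemize}
The relation is unchanged if other ladders from $V$ are used. Let $\tau(\eta)$ be the least ordinal equivalent to $\eta$.

\smallskip\noindent
\emph{Step 1: $\tau$ is coherent in $V[G]$.}
Let $\beta<\nu$ have cofinality at least $\lambda$. By (F2), $c_\beta$ is still a ladder in $V[G]$. By the coherence of $s^*$ and (F3), there is a club $D\subseteq\cf\beta$ in $V$ such that $s^*(c_\beta(i))=s^*(i)$ for all $i\in D\cap S^*$.

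Let $\eta\in S^*$ be a limit point of $D$, and put $\theta=\cf^V\eta$. We show that $c_\beta(\eta)\approx\eta$. In $V$, the map $c_\beta\circ c_\eta$ is a ladder on $c_\beta(\eta)$, so the two ordinals have the same $V$-cofinality. If $\theta<\kappa$, they are equivalent because $\eta\in D$.

If $\theta\geq\kappa$, the limit ordinals $i<\theta$ with $c_\eta(i)\in D$ form a club in $V$. For these $i$ we have $c_\eta(i)\in S^*$, and so $s^*(c_\beta(c_\eta(i)))=s^*(c_\eta(i))$. Again $c_\beta(\eta)\approx\eta$.

\smallskip\noindent
\emph{Step 2: in case (b), $\tau$ is canonical in $V[G]$.}
Let $\beta\in S^*$ and $\theta=\cf^V\beta<\lambda\leq\sigma$. Take a filtration $\langle x_\xi:\xi<\sigma\rangle$ of $\beta$ in $V$. For all large $\xi$ we have $\ran c_\beta\subseteq x_\xi$, and then
\[d_\xi(i)=\ot(x_\xi\cap c_\beta(i))\qquad(i<\theta)\]
defines in $V$ a ladder on $\ot x_\xi$.

For each limit $i<\theta$, the sequence $\langle x_\xi\cap c_\beta(i):\xi<\sigma\rangle$ is a filtration of $c_\beta(i)\in S^*$. Since $s^*$ is canonical and $\theta<\sigma$, there are club many $\xi<\sigma$ such that
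\[s^*(\ot x_\xi)=s^*(\beta)\quad\text{and}\quad s^*(d_\xi(i))=s^*(c_\beta(i))\text{ for all limit }i<\theta.\]
For these $\xi$ we have $\ot x_\xi\approx\beta$.

\smallskip\noindent
\emph{Step 3: reflection.}
By Lemma~\ref{formula} and (F3), there is a club $D\subseteq\lambda$ in $V$ such that $s^*=s$ on $D\cap S$. By Steps 1 and 2 and Lemma~\ref{inM}, $\tau$ belongs to $M$ and is coherent there. By Lemma~\ref{chang}, $\tau$ takes fewer than $\lambda$ values on some club $E\subseteq\lambda$ in $M$. We may assume that $E$ consists of limit points of $D$.

Suppose that $\xi,\xi'\in E$ and $\xi\approx\xi'$. We claim that $j(s)(e(\xi))=j(s)(e(\xi'))$. Let $\theta$ be the common $V$-cofinality of $\xi$ and $\xi'$. If $\theta<\kappa$, then
\[s(\xi)=s^*(\xi)=s^*(\xi')=s(\xi'),\]
and \eqref{small} proves the claim. If $\theta\geq\kappa$, there is a club $C\subseteq\theta$ in $V$ on which $c_\xi$ and $c_{\xi'}$ take values in $D$ and on which $s^*\circ c_\xi=s^*\circ c_{\xi'}$. Then $s\circ c_\xi=s\circ c_{\xi'}$ on $C\cap S$, and \eqref{large} proves the claim.

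So $j(s)\circ e$ takes fewer than $\lambda$ values on $E$. In $M$, the map $e$ is a ladder on an ordinal below $j(\lambda)$ of cofinality $j(\kappa)$. The lemma follows by elementarity.
\end{proof}

\begin{lemma}\label{finest}
In $V$, there are an ordinal $\mu<\kappa$ and a good coloring $t:S\to\mu$ that determines every good coloring $u:S\to2$.
\end{lemma}

\begin{proof}
Suppose first that no good coloring, with any set of values, determines all good $2$-valued colorings. For $\alpha<\kappa$, recursively choose a good $t_\alpha:S\to2$ that is not determined by the product of $\langle t_\zeta:\zeta<\alpha\rangle$. This is possible because that product is good.

Let $s$ and $c$ be as in Lemma~\ref{key}. Let $C\subseteq\kappa$ be a club such that
\[X=\{s(c(i)):i\in C\}\subseteq{}^\kappa2\]
has size less than $\kappa$. As $\kappa$ is regular, there is $\alpha<\kappa$ such that distinct members of $X$ have distinct restrictions to $\alpha$. By coherence, there is a club $C'\subseteq C$ such that $t_\zeta(c(i))=t_\zeta(i)$ for all $i\in C'$ and all $\zeta\leq\alpha$.

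Let $i,i'\in C'$ satisfy $t_\zeta(i)=t_\zeta(i')$ for all $\zeta<\alpha$. Then $s(c(i))$ and $s(c(i'))$ agree below $\alpha$, so they are equal. Hence $t_\alpha(i)=t_\alpha(i')$. This contradicts the choice of $t_\alpha$.

Thus some good coloring $p$ determines all good $2$-valued colorings. By Lemma~\ref{chang}, $p$ takes fewer than $\kappa$ values on a club of $\kappa$. Choose $\mu<\kappa$ and a map $h:\ran p\to\mu$ that is injective on those values. Then $t=h\circ p$ is as required.
\end{proof}

\subsection{The contradiction}\label{end}
Let $t:S\to\mu$ be given by Lemma~\ref{finest}, and put $k=j(t)(\kappa)<\mu$. In $V$ define
\[A=\{\xi\in S:t(\xi)=k\},\qquad B=\{\xi<\lambda:\cf^V\xi=\kappa\}.\]

Since $\kappa\in j(A\cap\kappa)$, the set $A\cap\kappa$ is stationary in $\kappa$ in $V$. By coherence, $A$ is stationary in every $\beta\in B$. Every club of $\lambda$ has a limit point in $B$, so both $A$ and $B$ are stationary in $\lambda$. By (F3), they remain stationary in $V[G]$. By Lemma~\ref{formula}, there is a club $D\subseteq\lambda$ such that
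\begin{equation}\label{constant}
j(t)(\xi)=k\qquad\text{for all }\xi\in D\cap(A\cup B).
\end{equation}

Define $r:S^*\to2$ by setting $r(\eta)=1$ if and only if $\cf^V\eta=\kappa$. Ladders from $V$, and in case (b) filtrations from $V$, witness that $r$ is good in $V[G]$. By Lemma~\ref{inM}, $r$ belongs to $M$ and is good there.

By elementarity, $j(t)$ determines $r$. But $r$ is $0$ on the stationary set $A$ and $1$ on the stationary set $B$. This contradicts \eqref{constant} and proves Theorem~\ref{A}. \qed

\section{Proofs of Corollary \ref{B} and Theorem \ref{C}}

We use the following standard facts; see \cite{F3} and the introduction of \cite{E1}. Let $I$ be a normal fine ideal on $Z\subseteq\mathcal P(\theta)$. In the generic ultrapower, the identity function represents $j[\theta]$, so $\theta$ lies in the well-founded part. If $I$ is $\kappa$-complete, then $j\rest\kappa$ is the identity. If $I$ is $\theta^+$-saturated, then the ultrapower is well-founded and closed under $\theta$-sequences.

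\begin{proof}[Proof of Corollary~\ref{B}]
Let $\kappa=\mu^+$ and $\lambda=\kappa^+$.

(1) Let $j:V\to M\subseteq V[G]$ be a counterexample. By closure, $\kappa<j(\kappa)=(\mu^+)^M=(\mu^+)^{V[G]}$. Since $\lambda$ is preserved, $j(\kappa)=\lambda$. This contradicts Theorem~\ref{A}(b) with $\rho=\kappa$.

(2) The generic ultrapower $M$ by such an ideal is closed under $\lambda$-sequences. By \L o\'s's theorem, $j(\kappa)=\ot j[\lambda]=\lambda$. The same holds if $[\lambda]^\kappa$ is defined by cardinality rather than order type, since $\lambda$ remains a cardinal. The critical point is $\kappa$ by $\kappa$-completeness. This contradicts (1).

(3) Here $\mu$ is regular. In either formulation, $\Col(\mu,\kappa)$ adds an embedding $j:V\to M$ whose critical point $\delta$ lies in $[\kappa,\kappa^{+n}]$ and in the well-founded part of $M$. Write $\delta=\eta^+$. Then $\delta$ has size at most $\eta$ in $M$, so the forcing collapses $\delta$.

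We claim that $\eta^{<\mu}<\delta$ in $V$. Otherwise take an injection $a:\delta\to{}^{<\mu}\eta$. The forcing is $\mu$-closed, so $x=j(a)(\delta)$ belongs to $V$, and $j(x)=x$. By elementarity $x=a(i)$ for some $i<\delta$. Then $j(a)(i)=j(a)(\delta)$, although $j(a)$ is injective.

If $\delta>\kappa$, then $|\Col(\mu,\kappa)|\leq\eta^{<\mu}<\delta$, and $\delta$ is not collapsed. So $\delta=\kappa$ and $\mu^{<\mu}=\mu$. Thus $\Col(\mu,\kappa)$ has size $\kappa$ and is $\kappa^+$-c.c. In both formulations $M$ is now well-founded and closed under $\lambda$-sequences, with $j(\kappa)=\lambda$. This contradicts (1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
Put $\rho=\kappa$ and $\lambda=\kappa^+$. Suppose that $\lambda^+$ and all stationary subsets of $\lambda$ are preserved. We follow case (b) of Section~\ref{proofA}. Now $\sigma=\lambda$ and $\nu=(\lambda^+)^V$, and (F1) and (F2) still hold. In place of (F3) we have:
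\begin{enumerate}
\item[(F3$'$)] If a subset of $\lambda$ belongs to $V$ and contains a club in $V[G]$, then it contains a club in $V$.
\end{enumerate}
Fact (F3) was used only in Steps 1 and 3 of Lemma~\ref{key}, and to preserve the stationarity of $A$ and $B$ in \S\ref{end}. The last of these now holds by assumption.

Call a good coloring $t$ \emph{very good} if it also satisfies the following: whenever $\beta<\lambda$ has cofinality $\kappa$ and $\langle x_\xi:\xi<\kappa\rangle$ is a filtration of $\beta$, we have $t(\ot x_\xi)=t(\xi)$ for club many $\xi$. This class is closed under compositions and under products of fewer than $\kappa$ colorings.

The coloring $r$ of \S\ref{end} is very good in $M$. Indeed, if $\beta<\nu$ has cofinality $\lambda$ and $\langle x_\xi:\xi<\lambda\rangle\in V$ is a filtration of $\beta$, then $c_\beta[\xi]$ is a cofinal subset of $x_\xi$ for club many $\xi$. For these $\xi$ we have $\cf^V(\ot x_\xi)=\cf^V\xi$.

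It therefore suffices to prove Lemma~\ref{key} for very good $t_\alpha$. Lemma~\ref{finest} and \S\ref{end} then go through with ``very good'' in place of ``good''.

Let $\vec x\in V$ be a filtration of a limit ordinal $\eta<\lambda$. Then $j(\vec x)_\kappa=j[\eta]$ has order type $\eta$, and $\kappa\in j(C)$ for every club $C\subseteq\kappa$ in $V$. Hence $s^*(\eta)=s(\eta)$ for all $\eta\in S$, and $s^*(\eta)=s^*(\kappa)$ for all $\eta<\lambda$ of $V$-cofinality $\kappa$. The first equality removes the use of (F3) in Step 3.

Now let $\eta\in S^*$, and take a filtration $\langle x_\xi:\xi<\lambda\rangle$ of $\eta$ in $V$. Recall that $s^*$ is canonical. If $\cf^V\eta=\kappa$, it follows that $s^*(\eta)=s^*(\kappa)$. If $\cf^V\eta<\kappa$, then $s^*(\eta)$ is the value taken by $\xi\mapsto s(\ot x_\xi)$ on a club in $V[G]$. By (F3$'$), this value is taken on a club in $V$.

So $s^*$ is constant on the ordinals of $V$-cofinality $\kappa$, and its restriction to the rest of $S^*$ belongs to $V$. For $\beta<\nu$ of cofinality $\lambda$, the set of limit $i<\lambda$ with $s^*(c_\beta(i))=s^*(i)$ therefore belongs to $V$. Thus (F3$'$) supplies the club needed in Step 1.
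\end{proof}

\section{Proof of Theorem \ref{D}}

Write $j:W\to N$ also for the extended embedding. Then $M\subseteq N$. Let $F$ be the cofinality function of $V$, restricted to $\kappa_3$.

If $X\subseteq\beta<\kappa_3$, then $X$ can be computed from $j(X)$ and $j\rest\beta$. So the bounded subsets of $\kappa_3$ in $V$ belong to $M$, and those in $W$ belong to $N$. In particular, $\kappa_1$ is inaccessible in $V$. Also $j(F)$, which is the cofinality function of $M$ below $j(\kappa_3)$, extends $F$.

For limit $\eta<\kappa_3$ put $e(\eta)=\sup j[\eta]$. Since $j\rest\eta\in M$,
\begin{equation}\label{cof}
j(F)(e(\eta))=F(\eta).
\end{equation}
If $F(\eta)\geq\kappa_0$, then $j(F)(j(\eta))=j(F(\eta))>F(\eta)$, so $e(\eta)<j(\eta)$. The extended embedding is continuous at ordinals of $W$-cofinality less than $\kappa_0$. Hence
\begin{equation}\label{threshold}
F(\eta)\geq\kappa_0\iff\cf^W\eta\geq\kappa_0.
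\end{equation}

For $i=1,2,3$, let $R_i$ be the set of $V$-regular cardinals in $[\kappa_{i-1},\kappa_i)$. Then $j(R_1)=R_2$ and $j(R_2)=R_3$. By \eqref{threshold}, members of $R_1$ have cofinality at least $\kappa_0$ in $W$. By elementarity, members of $R_2$ have cofinality at least $\kappa_1$ in $N$, and hence in $W$. By elementarity again, members of $R_3$ have cofinality at least $\kappa_2$ in $N$, and hence in $W$.

In $W$, let $A$ be a set of ordinals, and let $\beta,\beta'<\kappa_3$ have uncountable cofinality. Write $\beta\sim_A\beta'$ if they have the same cofinality $\theta$ and there are ladders $c,c'$ on $\beta,\beta'$ and a club $D\subseteq\theta$ such that
\begin{equation}\label{sim}
F(c(\xi))\geq\alpha\iff F(c'(\xi))\geq\alpha
\qquad\text{for all }\xi\in D\text{ and }\alpha\in A.
\end{equation}
The choice of ladders is immaterial, and $\sim_A$ is an equivalence relation. We write $\sim_\alpha$ for $\sim_{\{\alpha\}}$. The same definition is made in $N$, using $j(F)$.

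To verify $\beta\sim_A\beta'$ in $N$, it suffices to have \eqref{sim} for continuous increasing cofinal maps $c,c'\in N$ on any ordinal $\theta$ of uncountable $N$-cofinality, with $D\in N$ club in $\theta$. One simply composes $c$ and $c'$ with a ladder on $\theta$.

\begin{lemma}\label{transfer}
Suppose that, in $W$, $A\subseteq\kappa_0$ and $\beta\sim_A\beta'$.
\begin{enumerate}[(1)]
\item If $\beta,\beta'\in R_2$, then $\beta\sim_{j(A)}\beta'$ in $N$.
\item If $\beta,\beta'\in R_1$, then $\beta\geq\alpha\iff\beta'\geq\alpha$ for every $\alpha\in j(A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $c,c'$ and $D\subseteq\theta$ witness \eqref{sim}.

(1) Let $\xi<\theta$ be a limit point of $D$. Then $e(\xi)\in j(D)$. By continuity, $j(c)(e(\xi))=e(c(\xi))$ and $j(c')(e(\xi))=e(c'(\xi))$. Apply $j$ to \eqref{sim}, evaluate at $e(\xi)$, and use \eqref{cof}. This gives
\[F(c(\xi))\geq\alpha\iff F(c'(\xi))\geq\alpha\qquad\text{for all }\alpha\in j(A).\]
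Since $c,c',D\in N$ and $\cf^N\theta=\cf^N\beta\geq\kappa_1$, the conclusion follows.

(2) Since $F(\theta)=\theta\geq\kappa_0$, we have $e(\theta)<j(\theta)$, and so $e(\theta)\in j(D)$. Also $j(c)(e(\theta))=e(\beta)$ and $j(c')(e(\theta))=e(\beta')$. By \eqref{cof}, $j(F)$ takes the values $\beta$ and $\beta'$ at these two ordinals. Now apply $j$ to \eqref{sim} and evaluate at $e(\theta)$.
\end{proof}

Suppose, towards a contradiction, that $W$ has only $m<\omega$ regular cardinals in $[\kappa_2,\kappa_3)$.

Let $\beta,\beta'\in R_3$ have the same cofinality in $W$, and let $c,c'\in W$ be ladders on them. For each limit $\xi$ in their domain, $c(\xi)$ and $c'(\xi)$ have the same cofinality in $W$. By \eqref{threshold}, and since $c,c'\in N$, we have $\beta\sim_{\kappa_0}\beta'$ in $N$. So in $N$ the relation $\sim_{\kappa_0}$ has at most $m$ classes on $R_3=j(R_2)$.

Define in $W$
\[A=\{\alpha<\kappa_0:\ \sim_\alpha\text{ has at most $m$ classes on }R_2\}.\]
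We have shown that $\kappa_0\in j(A)$. Hence $A$ is unbounded in $\kappa_0$.

Choose $k$ as large as possible such that, for some $\beta_1,\dots,\beta_k\in R_1$, the set
\[B=\{\alpha\in A: j(\beta_1),\dots,j(\beta_k)\text{ are pairwise $\sim_\alpha$-inequivalent in }W\}\]
is unbounded in $\kappa_0$. A largest $k$ exists, because $k=1$ works and no $k>m$ does. Fix such $\beta_1,\dots,\beta_k$.

Both $j(B)$ and $R_1$ are unbounded in $\kappa_1$. Choose $\alpha^*\in j(B)$ above $\beta_1,\dots,\beta_k$, and then $\beta\in R_1$ with $\beta\geq\alpha^*$. For $1\leq i\leq k$, define in $W$
\[B_i=\{\alpha\in B:j(\beta)\sim_\alpha j(\beta_i)\}.\]
By the maximality of $k$, the set $B\setminus(B_1\cup\dots\cup B_k)$ is bounded in $\kappa_0$. Since $\alpha^*>\kappa_0$, there is an $i$ with $\alpha^*\in j(B_i)$.

The set $B_i$ is nonempty, so $j(\beta)$ and $j(\beta_i)$ have the same cofinality in $W$. This cofinality is at least $\kappa_1>\kappa_0$. Fix ladders on the two ordinals and intersect the witnessing clubs for all $\alpha\in B_i$. This gives
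\[W\models j(\beta)\sim_{B_i}j(\beta_i).\]
By Lemma~\ref{transfer}(1), $N\models j(\beta)\sim_{j(B_i)}j(\beta_i)$. By elementarity, $W\models\beta\sim_{B_i}\beta_i$. But $\alpha^*\in j(B_i)$ and $\beta_i<\alpha^*\leq\beta$, which contradicts Lemma~\ref{transfer}(2). This proves Theorem~\ref{D}. \qed

\end{document}
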